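# The lower tail of the longest increasing subsequence for an arbitrary density

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\ell_n$ be the length of the longest increasing subsequence of $n$ independent points with density $p$ in the unit square. Deuschel and Zeitouni found the exponential rate of $\mathbb P(\ell_n\le t\sqrt n)$ for $p\equiv1$. For other densities they left open both the existence and the value of the rate. We prove that it exists for every density, and compute it through a convex variational problem with an explicit elementary integrand. We also find the limit of the conditioned sample and the sharp cubic behaviour of the rate near the typical value, and we prove existence of the rate in every dimension.

## 1. Introduction

Let $Q=[0,1]^d$, $d\ge2$, with the coordinatewise order. Let $Z_1,\dots,Z_n$ be independent with density $p$ on $Q$, and let $\ell_n$ be the size of the longest chain among them. A *path* is a coordinatewise nondecreasing Lipschitz curve, from $\mathbf 0$ to $\mathbf 1$ unless stated otherwise. For continuous $q\ge0$ put
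$$J(q)=\sup_{\text{paths }\Gamma}\int\big(q(\Gamma)\,\dot\Gamma_1\cdots\dot\Gamma_d\big)^{1/d}.$$
For $p\equiv1$, $\ell_n/n^{1/d}$ converges in probability to a constant $c_d\in(0,\infty)$ [BW], and $c_2=2$.

### Previous results

For $d=2$ and positive $p\in C^1$, Deuschel and Zeitouni proved that $\ell_n/\sqrt n\to2J(p)$ [DZ95], and found the upper tail, which depends on $p$ only through $J(p)$ [DZ99]. For the lower tail, building on Logan and Shepp [LS], they proved that when $p\equiv1$ and $0<t\le2$,
$$-\frac1n\log\mathbb P(\ell_n\le t\sqrt n)\to-1+\frac{t^2}4+2\log\frac t2-\Big(2+\frac{t^2}2\Big)\log\frac{2t^2}{4+t^2}.\tag{1}$$
For general $p$ they obtained only non-matching exponential bounds. Problem 1 of [DZ99] asks for the existence and the value of the limit. Problem 4 asks about $d>2$.

For the uniform planar model, the Poisson version of (1) is in [Se] and the moderate deviations are in [LMR]. Basu, Ganguly and Sly [BGS19] proved that the maximizing path delocalizes under lower-tail conditioning. For homogeneous lattice first-passage percolation, volume-order rate functions exist by [BGS21], and Verges [V] wrote them as integrals of a local cost that is not explicit. I know of no previous solution of Problem 1, or of the existence question in Problem 4.

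### New results

Define $\Phi:[0,\infty)\to[0,1]$ by $\Phi(s)=0$ for $s\ge1$ and
$$\boxed{\ \Phi\Big(\frac{\sin\phi}{\phi}\Big)=\frac1\pi\Big(\phi+\sin\phi\cos\phi-\frac{2\sin^2\phi}{\phi}\Big),\qquad0<\phi\le\pi.\ }\tag{2}$$
Call a function *monotone* if it is nondecreasing in each coordinate. Monotone functions are measurable and differentiable almost everywhere [CC], and $\partial_ih$ always denotes the pointwise derivative. Let $\mathcal M_t$ be the set of monotone $h:Q\to[0,t]$. Given a function $\Phi_d$, define
$$I_p(h)=\int_Qp\,\Phi_d\Big(\big(\partial_1h\cdots\partial_dh/p\big)^{1/d}\Big),\qquad R_p(t)=\min_{h\in\mathcal M_t}I_p(h),$$
$$S_p(t)=\max_{\lambda>0}\big\{\lambda R_p(t\lambda^{-1/d})-\lambda+1+\log\lambda\big\}.$$
The integrand is $0$ where $p=0$. We will show that both extrema are attained.

**Theorem 1.** *Let $d=2$ and $\Phi_2=\Phi$. For every probability density $p$ on $Q$ and every $t>0$,*
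$$\lim_{n\to\infty}\frac1n\log\mathbb P(\ell_n\le t\sqrt n)=-S_p(t).$$
*For a Poisson sample of intensity $np$, the limit is $-R_p(t)$.*

No regularity or positivity of $p$ is needed. The function $S_p$ is convex, hence continuous, so "$\le$" may be replaced by "$<$". In the notation of [DZ99, (1.4)], $2H_\mu(c)=S_p(2J(p)+c)$. This solves Problem 1.

**Theorem 2.** *For each $d\ge2$ there is a continuous, convex, nonincreasing $\Phi_d:[0,\infty)\to[0,1]$, vanishing exactly on $[c_d/d,\infty)$, such that for every density $p$ and every $t>0$,*
$$\lim_{n\to\infty}\frac1n\log\mathbb P(\ell_n\le tn^{1/d})=-S_p(t).$$
*The Poisson limit is $-R_p(t)$, and*
$$R_p(t)=\inf\Big\{\int_Qp\,\Phi_d\big((q/p)^{1/d}\big):\ q\in C(Q),\ q\ge0,\ dJ(q)\le t\Big\}.\tag{3}$$
*If $p$ is continuous and positive, then $S_p(t)>0$ exactly when $t<c_dJ(p)$.*

I do not obtain a closed form for $\Phi_d$ when $d\ge3$. Such a formula would determine $c_d$.

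The next result describes the sample when the deviation occurs. Put $\Theta(s)=1-\Phi(s)+\frac12s\Phi'(s)$. Explicitly, $\Theta(s)=1$ for $s\ge1$, and $\Theta(\sin\phi/\phi)=1-\phi/\pi+\sin^2\phi/(\pi\phi)$.

**Theorem 3.** *Let $d=2$. Let $\lambda$ attain the maximum defining $S_p(t)$, let $h$ minimize $I_{\lambda p}$ on $\mathcal M_t$, and put*
$$\rho_t=\lambda p\;\Theta\Big(\sqrt{h_xh_y/(\lambda p)}\Big).$$
*Conditionally on $\ell_n\le t\sqrt n$, we have $\frac1n\sum_if(Z_i)\to\int f\rho_t$ in probability for every bounded measurable $f$.*

In particular, taking $p\equiv1$, a uniform permutation with no increasing subsequence longer than $t\sqrt n$ has a deterministic permuton limit, with density $\rho_t$.

Finally, let $d=2$, let $p$ be smooth and positive near $Q$, and write $J=J(p)$. The length $|\Gamma|=\int\sqrt{p\dot x\dot y}$ is proper time for the Lorentzian metric $p\,dx\,dy$, so maximizing paths are smooth timelike geodesics. Suppose there is only one, $\Gamma_0$, parametrized by length $\tau\in[0,J]$. Put
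$$\kappa(\tau)=\Big(\frac2p\,\partial_x\partial_y\log p\Big)(\Gamma_0(\tau)),\qquad\mathcal E(\xi)=\int_0^J(\dot\xi^2+\kappa\xi^2)\,d\tau .$$

**Theorem 4.** *Suppose also that $\Gamma_0$ is nondegenerate, meaning that $\mathcal E$ is positive definite on $H_0^1(0,J)$. Then*
$$\lim_{\delta\downarrow0}\frac{S_p(2J-\delta)}{\delta^3}=\frac4{3K^2},\qquad K=\min_{0\le w\in H_0^1(0,J)}\Big\{\mathcal E(w)+\int_0^Jw^{-2/3}\Big\}.$$

For $p\equiv1$ this constant is $1/12$, in agreement with (1). Our proofs do not use (1), so this is an independent check of (2).

### Method

Sections 2 and 3 prove Theorem 2. Defining a local cost by subadditivity and then integrating it follows the strategy of [BGS21, V]. Functionals of monotone functions of the same form as $I_p$ appear in Sjöstrand's law of large numbers for unions of monotone subsequences [Sj].

Section 4 identifies $\Phi_2$ using Hammersley's process [AD] on a ring. The Bethe ansatz there is a continuous-space analogue of the one used by Derrida and Lebowitz for the exclusion process [DL]. It is also related to the five-vertex computation in [GKW]. Sections 5 and 6 prove Theorems 3 and 4.

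## 2. The local cost

Let $B$ be a box, $g$ a monotone function and $r\ge0$. Let $D_B(g,r)$ be the event that every nonempty chain $z_1<\dots<z_m$ of sample points in $B$ satisfies
$$m\le g(z_m)-g(z_1)+r.$$
This event holds if $B$ contains no points. It is *decreasing*, that is, preserved by deleting points. We use three elementary facts.

**(F1)** If $|g-g'-c|\le r'$ on $B$ for a constant $c$, then $D_B(g,r)\subset D_B(g',r+2r')$.

**(F2)** Suppose $B$ is covered by cells of a grid, and each chain in $B$ meets at most $j$ cells. If $D_C(g,r)$ holds for every cell $C$, then $D_B(g,jr)$ holds. Indeed, cut a chain into its consecutive blocks in the cells, add the inequalities, and use monotonicity of $g$ between blocks.

**(F3)** For Poisson processes with intensities $f,f'\in L^1$ and a nonempty decreasing event $\Omega$,
$$|\log\mathbb P_f(\Omega)-\log\mathbb P_{f'}(\Omega)|\le\|f-f'\|_1 .$$
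Indeed, superposition gives $\mathbb P_{f'}(\Omega)\ge\mathbb P_{f\vee f'}(\Omega)\ge e^{-\|f-f'\|_1}\mathbb P_f(\Omega)$, and the roles of $f$ and $f'$ can be exchanged.

For a Poisson process of unit intensity and $a\in[0,\infty)^d$, put
$$\sigma_M(a,\varepsilon)=-M^{-d}\log\mathbb P\big(D_{[0,M]^d}(a\cdot x,\varepsilon M)\big)\in[0,1].$$
This is nonincreasing in $a$ and in $\varepsilon$.

**Lemma 5.** *The limits*
$$\sigma(a)=\lim_{\varepsilon\downarrow0}\liminf_{M\to\infty}\sigma_M(a,\varepsilon)=\lim_{\varepsilon\downarrow0}\limsup_{M\to\infty}\sigma_M(a,\varepsilon)$$
*agree. Moreover $\sigma(a)=\Phi_d((a_1\cdots a_d)^{1/d})$ for a nonincreasing, right-continuous function $\Phi_d$ that vanishes exactly on $[c_d/d,\infty)$.*

*Proof.* Let $T$ be a positive diagonal matrix of determinant $1$. The map $x\mapsto Tx$ turns the event for slope $Ta$ on $[0,M]^d$ into the event for slope $a$ on $T[0,M]^d$. Cover the latter box by $(1+o(1))(M/m)^d$ cubes of fixed side $m$. For large $M$, a chain meets at most $CM/m$ of them, where $C=1+\operatorname{tr}T$. By (F2) and independence,
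$$\limsup_{M\to\infty}\sigma_M(Ta,C\varepsilon)\le\sigma_m(a,\varepsilon).$$
Take the lower limit in $m$ and let $\varepsilon\downarrow0$. The choice $T=\mathrm{Id}$ shows that the two limits agree. Using both $T$ and $T^{-1}$ gives $\sigma(Ta)=\sigma(a)$. So the formula holds for positive $a$, with $\Phi_d(s)=\sigma(s\mathbf 1)$.

Since $\sigma_M(a+\delta\mathbf 1,\varepsilon)\ge\sigma_M(a,\varepsilon+d\delta)$, we have $\sigma(a+\delta\mathbf 1)\uparrow\sigma(a)$ as $\delta\downarrow0$. This gives right-continuity and extends the formula to all $a\ge0$.

Write $L(B)$ for the size of the longest chain in $B$. Let $s\ge c_d/d$ and fix an integer $j>2ds/\varepsilon$. With probability tending to one, all boxes $[u,v]\subset[0,M]^d$ with corners in $(M/j)\mathbb Z^d$ satisfy
$$L([u,v])\le c_d\prod_i(v_i-u_i)^{1/d}+o(M)\le s\sum_i(v_i-u_i)+o(M).$$
Rounding the endpoints of a chain outwards to this grid shows that $\sigma_M(s\mathbf 1,\varepsilon)\to0$.

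Now let $s<c_d/d$. Choose $\varepsilon,m>0$ with $(1-\varepsilon)\,\mathbb EL([0,m]^d)>(ds+\varepsilon)m$. The cube $[0,M]^d$ contains order $M^{d-1}$ disjoint diagonal strings of $m$-cubes, each with at least $(1-\varepsilon)M/m$ cubes. Chains in the cubes of one string can be concatenated. By Chernoff's bound, each string contains a chain longer than $(ds+\varepsilon)M$ except with probability $e^{-cM}$. The strings are independent, so $\Phi_d(s)>0$. ∎

From now on $I_p$ is defined using this $\Phi_d$, so that $I_p(h)=\int p\,\sigma(p^{-1/d}\nabla h)$. Give monotone functions the topology of pointwise convergence. By Tychonoff's theorem, $\mathcal M_t$ is compact. Let $\mathbb P_N$ be the Poisson law of intensity $N^dp$ on $Q$.

**Lemma 6.** *Let $p$ be continuous and positive, and let $h:Q\to\mathbb R$ be monotone.*

*(a) For every $\eta>0$, $\ \limsup_N-N^{-d}\log\mathbb P_N(D_Q(Nh,\eta N))\le I_p(h)$.*

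*(b) For every $\beta>0$ there are a neighbourhood $U$ of $h$, a number $\eta>0$, and events $\Omega_N\supset\bigcup_{g\in U}D_Q(Ng,\eta N)$ such that $\liminf_N-N^{-d}\log\mathbb P_N(\Omega_N)\ge I_p(h)-\beta$.*

*Proof.* Divide $Q$ into $k^d$ equal cubes. For $x$ in the cell $B$, let $c^+_{k,\varepsilon}(x)$ and $c^-_{k,\varepsilon}(x)$ be the upper and lower limits, as $N\to\infty$, of
$$-(k/N)^d\log\mathbb P_N\big(D_B(Nh,\varepsilon N/k)\big).$$
They lie in $[0,\max p]$.

Suppose $h$ is differentiable at $x$, and put $\lambda=p(x)$ and $a=\lambda^{-1/d}\nabla h(x)$. As $k\to\infty$, on the cell containing $x$ the function $h$ is within $o(1/k)$ of its tangent function, and $p=\lambda+o(1)$. Apply (F1) and (F3), and dilate by $N\lambda^{1/d}$. This gives
$$\lambda\liminf_M\sigma_M(a,2\varepsilon\lambda^{-1/d})\le\liminf_kc^-_{k,\varepsilon}(x)\le\limsup_kc^+_{k,\varepsilon}(x)\le\lambda\sigma(a).\tag{4}$$

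(a) A chain meets at most $dk$ cells. By (F2) and independence, the upper limit in (a) is at most $\int c^+_{k,\eta/d}$. Let $k\to\infty$, and use (4) and the reverse Fatou lemma.

(b) By (4), Fatou's lemma and monotone convergence, there is $\varepsilon>0$ with $\liminf_k\int c^-_{k,7\varepsilon}>I_p(h)-\beta$. Call a closed cell $B$ *good* if $h$ is within $\varepsilon/k$ of an affine function $\alpha_B$ on $B$. By almost everywhere differentiability, the total volume of the other cells tends to $0$. Fix $k$ so that the integral of $c^-_{k,7\varepsilon}$ over the good cells exceeds $I_p(h)-\beta$.

Take a fine finite grid in each good cell $B$, including its corners. If a monotone $g$ is close enough to $h$ at the grid points, then sandwiching between grid points gives $|g-\alpha_B|\le2\varepsilon/k$ throughout $B$. Hence $|g-h|\le3\varepsilon/k$ on $B$. These finitely many conditions define $U$. By (F1) and independence, the claim holds with $\eta=\varepsilon/k$ and
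$$\Omega_N=\bigcap_{B\text{ good}}D_B(Nh,7\varepsilon N/k).\qquad∎$$

**Corollary 7.** *Let $p$ be continuous and positive.*

*(i) $I_p$ is lower semicontinuous.*

*(ii) If $\mathcal C\subset\mathcal M_t$ is closed and $\Omega'_N\subset\bigcup_{g\in\mathcal C}D_Q(Ng,1)$ are events, then*
$$\liminf_N-N^{-d}\log\mathbb P_N(\Omega_N')\ge\inf_{\mathcal C}I_p.$$

*(iii) $\sigma$ is convex. Hence $\Phi_d$ is convex and continuous.*

*Proof.* For (i), apply Lemma 6(a) to any $g$ in the neighbourhood $U$ from Lemma 6(b). This gives $I_p(g)\ge I_p(h)-\beta$. For (ii), cover $\mathcal C$ by finitely many such neighbourhoods and take a union bound.

For (iii), let $\bar a=\theta a+(1-\theta)a'$ with $a\ne a'$ and $0<\theta<1$. Let $\zeta$ be continuous and $1$-periodic, with slope $1-\theta$ on $(0,\theta)$ and slope $-\theta$ on $(\theta,1)$. The functions
$$h_j(x)=\bar a\cdot x+j^{-1}\zeta\big(j(a-a')\cdot x\big)$$
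have gradients $a$ and $a'$, on sets whose volumes tend to $\theta$ and $1-\theta$. They are monotone and converge to $\bar a\cdot x$. By (i) with $p\equiv1$, $\sigma(\bar a)\le\theta\sigma(a)+(1-\theta)\sigma(a')$. ∎

## 3. Proof of Theorem 2

### The Poisson sample

We claim that for every nonnegative $p\in L^1(Q)$ and every $t>0$, the minimum $R_p(t)$ is attained and
$$-N^{-d}\log\mathbb P_N\big(L(Q)\le tN\big)\to R_p(t).\tag{5}$$
Since $I_p$ is convex, $R_p$ is convex, hence continuous on $(0,\infty)$.

First let $p$ be continuous and positive. The minimum is attained by compactness and Corollary 7(i). If $h\in\mathcal M_{t-\eta}$, then $D_Q(Nh,\eta N)$ implies $L(Q)\le tN$. So by Lemma 6(a), the upper limit in (5) is at most $R_p(t-\eta)$ for every small $\eta>0$.

Conversely, suppose $L(Q)\le tN$. Then $g(v)=L([\mathbf 0,v])/N$ belongs to $\mathcal M_t$. The event $D_Q(Ng,1)$ holds, because $Ng$ increases by at least one at each step of a chain. Corollary 7(ii) completes the proof of (5) in this case.

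For general $p$, note that the left side of (5) is $1$-Lipschitz in $p\in L^1$ by (F3). The same is true of $I_p(h)$ for each $h$. Indeed, with $s=b\lambda^{-1/d}$, the derivative of $\lambda\mapsto\lambda\Phi_d(b\lambda^{-1/d})$ is $\Phi_d(s)-s\Phi_d'(s)/d$ almost everywhere. This lies in $[0,1]$, since convexity gives $0\le-s\Phi_d'(s)\le\Phi_d(0)-\Phi_d(s)$. So both (5) and lower semicontinuity extend by approximation in $L^1$.

### A fixed number of points

Let $\int p=1$ and $a_m=\mathbb P(\ell_m\le tn^{1/d})$, which is nonincreasing in $m$. Put
$$\mathcal Z_n(\theta)=\sum_{m\ge0}\frac{(ne^\theta)^m}{m!}a_m .$$
By (5) with $N^d=ne^\theta$,
$$\frac1n\log\mathcal Z_n(\theta)\to G(\theta):=e^\theta\big(1-R_p(te^{-\theta/d})\big).$$
The function $G$ is convex, being a limit of convex functions. A corner of the convex function $R_p$ would produce a concave corner of $G$, which is impossible. So $R_p$ and $G$ are $C^1$.

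Since $0\le G\le e^\theta$, we have $G'(-\infty)=0$. Taking $h$ linear shows that $R_p(\infty)=0$. The nonnegative concave function $1-R_p(s)$ is therefore at least $cs$ for small $s$, with $c>0$. Thus $G(\theta)\ge c'e^{(1-1/d)\theta}$ for large $\theta$, and $G'(+\infty)=\infty$. In particular, the maximum
$$S_p(t)=\max_\theta\{1+\theta-G(\theta)\}$$
is attained.

Keeping only the term $m=n$ of $\mathcal Z_n$ gives $\limsup\frac1n\log a_n\le G(\theta)-\theta-1$ for every $\theta$. This is the required upper bound.

For the lower bound, take $\varepsilon\in(0,1)$ and choose $\theta$ with $G'(\theta)=1+\varepsilon$. These values of $\theta$ are bounded uniformly in $\varepsilon$. By Chernoff's bound and differentiability of $G$, the terms with $n\le m\le(1+2\varepsilon)n$ make up a fraction $1-o(1)$ of $\mathcal Z_n(\theta)$. For these terms $a_m\le a_n$, so
$$(1-o(1))\,\mathcal Z_n(\theta)\le a_n\exp\{n(1+\theta+2\varepsilon|\theta|)\}.$$
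Hence $\liminf\frac1n\log a_n\ge-S_p(t)-2\varepsilon|\theta|$. Let $\varepsilon\downarrow0$.

### Formula (3)

Given an admissible $q$, let $h(v)$ be $d$ times the supremum of $\int(q\prod_i\dot\Gamma_i)^{1/d}$ over paths from $\mathbf 0$ to $v$. Then $h\in\mathcal M_t$. Appending a short segment in a positive direction $u$ gives $\nabla h\cdot u\ge d(q\prod_iu_i)^{1/d}$ at interior points of differentiability. Optimizing over $u$ gives $\prod_i\partial_ih\ge q$. This proves "$\le$" in (3).

Conversely, extend $h\in\mathcal M_t$ to $\mathbb R^d$ by composing it with the coordinatewise projection onto $Q$. Let $h_\varepsilon$ be its mollification, and put $q_\varepsilon=\prod_i\partial_ih_\varepsilon$. The arithmetic–geometric mean inequality gives $dJ(q_\varepsilon)\le t$. The distributional derivatives of a monotone function dominate its pointwise derivatives, so $\liminf_{\varepsilon\to0} q_\varepsilon\ge\prod_i\partial_ih$ almost everywhere. The reverse Fatou lemma proves "$\ge$".

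### Positivity

Always $S_p\ge R_p$. If $R_p(t)=0$, then $R_p'(t)=0$, so $G(0)=G'(0)=1$ and $S_p(t)=0$. Thus $S_p$ and $R_p$ have the same zeros.

Let $p$ be continuous and positive. If $t\ge c_dJ(p)$, then $q=(c_d/d)^dp$ in (3) gives $R_p(t)=0$. Conversely, if $R_p(t)=0$, a minimizer satisfies $\nabla h\cdot u\ge c_d(p\prod_iu_i)^{1/d}$ almost everywhere, for all $u\ge0$. Mollify this inequality and integrate along a path shrunk slightly towards the centre of $Q$. Removing the mollification and then the shrinking gives $t\ge c_dJ(p)$. ∎

## 4. The planar cost: proof of Theorem 1

It remains to prove that $\Phi_2=\Phi$. Put
$$\psi(b)=\sigma(1,b)=\Phi_2(\sqrt b),\qquad\Xi(\gamma)=\min_{b\ge0}\{\psi(b)+\gamma b\}\quad(\gamma>0).$$
We compute $\Xi$ from an eigenvalue of Hammersley's process on a ring.

### The ring

Fix $k\ge2$. A state is a nondecreasing real sequence $x=(x_i)_{i\in\mathbb Z}$ with $x_{i+k}=x_i+k$. Modulo translation, the state space is compact. Take a unit Poisson process on $[0,k)\times(0,\infty)$ and extend it periodically in the first coordinate. At a point $(y,\tau)$, the particle $i$ with $x_{i-1}<y\le x_i$ jumps to $y$.

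The total jump rate is $k$. The generator is $\mathcal A-k$, where
$$\mathcal Af(x)=\sum_{i=1}^k\int_{x_{i-1}}^{x_i}f(x_1,\dots,x_{i-1},y,x_{i+1},\dots,x_k)\,dy,\qquad x_0=x_k-k.$$
The height function $H(y,\tau)=\max\{i:x_i(\tau)\le y\}$ is monotone and satisfies $H(y+k,\tau)=H(y,\tau)+k$. The total displacement is
$$Y(T)=\sum_{i=1}^k\big(x_i(0)-x_i(T)\big)=\int_0^k\big(H(y,T)-H(y,0)\big)\,dy.$$
Two standard properties hold almost surely (compare [AD]).

**(H1)** The event $D_{[0,k]^2}(H,1)$ holds. This is because $H(y,\tau)=H(y,\tau-)+1$ at each Poisson point.

**(H2)** If $H(y,T)>H(y,0)$, there is a chain $(y_1,\tau_1)<\dots<(y_m,\tau_m)\le(y,T)$ of points of the periodic process with $H(y,T)=H(y_1,0)+m$.

To prove (H2), let $i=H(y,T)$. Particle $i$ has moved. Its last jump was at a point $(y',\tau')\le(y,T)$, and $H(y',\tau'-)=i-1$. Repeat from $(y',\tau'-)$, stopping when $H(y',\tau'-)=H(y',0)$.

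### A positive eigenfunction

Let $W$ be the principal branch of the Lambert function, so that $W(u)e^{W(u)}=u$. We use the following facts [CGHJK]. The function $W$ is analytic on $\mathbb C\setminus(-\infty,-1/e]$, vanishes at $0$, and commutes with conjugation. It maps the upper half-plane and the positive axis into themselves. For $0<\phi<\pi$, its boundary value from above at $-r(\phi)$ is $\zeta(\phi)$, where
$$r(\phi)=\frac{\phi}{\sin\phi}e^{-\phi\cot\phi},\qquad\zeta(\phi)=-\phi\cot\phi+\mathrm i\phi .$$
For $r>0$ and $1\le j\le k$ put
$$z_j=W\big(re^{\mathrm i\pi(2j-k-1)/k}\big),\qquad\gamma_k=\frac1k\sum_jz_j,\qquad\Theta_k=\frac1k\sum_j\frac1{z_j}.$$
The $z_j$ are distinct, nonzero and continuous in $r$. Conjugation permutes them, so $\gamma_k$ and $\Theta_k$ are real. Also $(z_je^{z_j})^k=C:=(-1)^{k+1}r^k$ for every $j$.

**Lemma 8.** *The function*
$$f_r(x)=\frac{\det\big[z_j^{\,i-1}e^{z_jx_i}\big]_{i,j=1}^k}{\prod_{i<j}(z_j-z_i)}$$
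*is strictly positive on the state space, and $\mathcal Af_r=k\Theta_kf_r$.*

*Proof.* Let $v_i(y)$ be the row vector $(z_j^{i-1}e^{z_jy})_j$. The $i$th term of $\mathcal A$ replaces row $i$ of the determinant by
$$\int_{x_{i-1}}^{x_i}v_i(y)\,dy=v_{i-1}(x_i)-v_{i-1}(x_{i-1}).$$
For $i\ge2$, the subtracted vector is row $i-1$. For $i=1$, it is $v_0(x_k-k)=C^{-1}v_k(x_k)$, a multiple of row $k$. In both cases it contributes nothing. The remaining vector is row $i$ with its $j$th entry divided by $z_j$. Summing over $i$ in the permutation expansion multiplies the determinant by $\sum_j1/z_j$. This proves the eigenvalue equation.

The function $f_r$ is symmetric in the $z_j$, hence real. It satisfies $f_r(x+c)=e^{k\gamma_kc}f_r(x)$, and $f_r(0,\dots,0)=1$ by Vandermonde's formula. So it suffices to prove positivity on the compact set of states with $x_1=0$. The set of $r$ for which positivity holds is open.

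This set contains all small $r$. As $r\to0$, all $z_j\to0$, and $f_r$ converges uniformly to the determinant whose $(i,j)$ entry is the coefficient of $z^{j-1}$ in $z^{i-1}e^{zx_i}$. That matrix is triangular with unit diagonal.

The set is also closed in $(0,\infty)$. At a limit point $r$ we have $f_r\ge0$. If $f_r(x)=0$, then $\mathcal Af_r(x)=0$. By continuity, $f_r$ then vanishes at every state obtained by moving one $x_i$ within $[x_{i-1},x_i]$. Moving $x_2,\dots,x_k$ to $x_1$ in turn gives $f_r(x_1,\dots,x_1)=0$. But this value is $e^{k\gamma_kx_1}>0$, a contradiction.

By connectedness, positivity holds for every $r>0$. ∎

The number of jumps up to time $T$ is Poisson with mean $kT$, and the jump chain has kernel $\mathcal A/k$. Hence $\mathbb E_xf_r(x(T))=e^{k(\Theta_k-1)T}f_r(x)$. The function $F=f_r\exp(-\gamma_k\sum_{i=1}^kx_i)$ is positive, continuous and translation invariant, and
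$$\mathbb E_x\big[e^{-\gamma_kY(T)}F(x(T))\big]=e^{k(\Theta_k-1)T}F(x).$$
Let $x^-$ minimize $F$ and let $x^+$ maximize it. Then, for every $T$,
$$\mathbb E_{x^-}e^{-\gamma_kY(T)}\le e^{k(\Theta_k-1)T}\le\mathbb E_{x^+}e^{-\gamma_kY(T)}.\tag{6}$$

Now fix $\phi\in(0,\pi)$, take $r=r(\phi)$, and let $k\to\infty$. The averages $\gamma_k$ and $\Theta_k$ are Riemann sums along the arc $z=W(re^{\mathrm i\theta})$, $|\theta|<\pi$. The arc runs from $\bar\zeta$ to $\zeta$ and avoids $(-\infty,0]$. On it, $\mathrm i\,d\theta=(1+1/z)\,dz$. Therefore
$$\gamma_k\to\gamma:=\frac1{2\pi\mathrm i}\int_{\bar\zeta}^{\zeta}(z+1)\,dz=\frac{\phi-\phi^2\cot\phi}{\pi}>0,\tag{7}$$
$$\Theta_k\to\Theta_\infty:=\frac1{2\pi\mathrm i}\int_{\bar\zeta}^{\zeta}\Big(\frac1z+\frac1{z^2}\Big)dz=1-\frac\phi\pi+\frac{\sin^2\phi}{\pi\phi}.\tag{8}$$
In (8) we used $\zeta=(\phi/\sin\phi)e^{\mathrm i(\pi-\phi)}$.

### Comparing the ring with the box

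**Lemma 9.** $\Xi(\gamma)=1-\Theta_\infty$.

*Proof that $1-\Theta_\infty\ge\Xi(\gamma)$.* Start from $x^+$, take $T=k$, and put $g(u,v)=(H(ku,kv)-H(0,0))/k$ on $Q$. If $Y(k)\le bk^2$, then
$$g(1,v)-g(0,v)=1\ \text{ for all }v,\qquad\int_0^1\big(g(u,1)-g(u,0)\big)\,du\le b.\tag{9}$$
It follows that $g(0,1)\le b+1$, so $g\in\mathcal M_{b+2}$.

Conditions (9) define a closed subset of $\mathcal M_{b+2}$, because the integral is a uniform limit of Riemann sums on $\mathcal M_{b+2}$. Every function in this subset has $\int\partial_1g\le1$ and $\int\partial_2g\le b$. By Jensen's inequality and monotonicity of $\sigma$, it has $\int\sigma(\nabla g)\ge\psi(b)$. So (H1) and Corollary 7(ii), with $N=k$ and $p\equiv1$, give
$$\mathbb P_{x^+}\big(Y(k)\le bk^2\big)\le e^{-k^2(\psi(b)-o(1))}.$$
Split the values of $Y(k)/k^2$ in $[0,2/\gamma]$ into finitely many short intervals. Larger values contribute at most $e^{-(2-o(1))k^2}$ to $\mathbb E_{x^+}e^{-\gamma_kY(k)}$, while $\Xi\le1$. Letting the interval length tend to $0$ gives
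$$\limsup_kk^{-2}\log\mathbb E_{x^+}e^{-\gamma_kY(k)}\le-\Xi(\gamma).$$
Now apply the right inequality in (6).

*Proof that $1-\Theta_\infty\le\Xi(\gamma)$.* Start from $x^-$, with $k$ large enough that $\gamma_k>0$. Fix $b\ge0$ and $\varepsilon\in(0,1)$. Put $a=(1-\varepsilon,b)$ and $T=jk$ for an integer $j$. Consider the event that $D_B(a\cdot z,\varepsilon k)$ holds for each of the $j$ squares $B$ of side $k$ that make up $[0,k]\times[0,T]$. Its probability is $e^{-kT\sigma_k(a,\varepsilon)}$. On this event, the same property holds for all periodic translates of these squares.

A chain as in (H2) meets at most $(y-y_1)/k+j+1$ squares. Adding the inequalities as in (F2) gives
$$m\le(1-\varepsilon)(y-y_1)+bT+\varepsilon(y-y_1+T+k)\le y-y_1+(b+\varepsilon)T+k.$$
Periodicity gives $H(y,0)-H(y_1,0)\ge y-y_1-k$. Hence $H(y,T)-H(y,0)\le(b+\varepsilon)T+2k$ for all $y$, and $Y(T)\le k(b+\varepsilon)T+2k^2$.

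Insert this in the left inequality of (6) and let $j\to\infty$. We get
$$1-\Theta_k\le\sigma_k(a,\varepsilon)+\gamma_k(b+\varepsilon).$$
Letting $k\to\infty$ gives $1-\Theta_\infty\le\psi((1-\varepsilon)b)+\gamma(b+\varepsilon)$. Let $\varepsilon\downarrow0$ and minimize over $b$. ∎

### Conclusion

By (8) and Lemma 9, $\pi\,\Xi(\gamma(\phi))=\phi-\sin^2\phi/\phi$. Differentiating this and (7) gives
$$\pi\frac{d\gamma}{d\phi}=1-2\phi\cot\phi+\frac{\phi^2}{\sin^2\phi}=|1+\zeta|^2>0,\qquad\pi\frac{d\,\Xi}{d\phi}=\frac{\sin^2\phi}{\phi^2}\,|1+\zeta|^2 .$$
So $\Xi'(\gamma)=\sin^2\phi/\phi^2$. Any minimizer $b$ in the definition of $\Xi(\gamma)$ is a supergradient of $\Xi$ at $\gamma$, so $b=\sin^2\phi/\phi^2$. Therefore
$$\Phi_2\Big(\frac{\sin\phi}\phi\Big)=\Xi(\gamma)-\gamma b=\frac1\pi\Big(\phi+\sin\phi\cos\phi-\frac{2\sin^2\phi}\phi\Big).$$
This identifies $\Phi_2$ on $(0,1)$. Continuity and monotonicity give the remaining values, and Theorem 1 now follows from Theorem 2. ∎

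For later use, differentiating (2) gives $\Phi'(\sin\phi/\phi)=-\frac2\pi(\sin\phi-\phi\cos\phi)$. So $\Phi$ is $C^1$ on $[0,\infty)$ and strictly convex on $[0,1]$. Also
$$\Psi(V):=\Phi(1-V/2)\sim\frac{2\sqrt3}{5\pi}V^{5/2}\qquad(V\downarrow0).\tag{10}$$

## 5. Proof of Theorem 3

For real $u$ and $g\in\mathcal M_t$ put
$$p_u=\lambda pe^{uf},\qquad\Lambda(u,g)=\int p_u-I_{p_u}(g),\qquad\Lambda(u)=\max_{g\in\mathcal M_t}\Lambda(u,g).$$
Scaling gives $R_{\lambda p}(t)=\lambda R_p(t/\sqrt\lambda)$, so $S_p(t)=1+\log\lambda-\Lambda(0)$.

For a Poisson sample of intensity $np_u$, keeping only configurations with exactly $n$ points gives
$$\mathbb P\big(L(Q)\le t\sqrt n\big)\ge e^{-n\int p_u}\,\frac{(n\lambda)^n}{n!}\;\mathbb E\big[e^{u\sum_if(Z_i)};\ \ell_n\le t\sqrt n\big].$$
By (5) and Theorem 1,
$$\limsup_n\frac1n\log\mathbb E\big[e^{u\sum_if(Z_i)}\,\big|\,\ell_n\le t\sqrt n\big]\le\Lambda(u)-\Lambda(0).$$
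By Chernoff's bound, it suffices to show that
$$\Lambda(u)-\Lambda(0)\le u\int f\rho_t+o(|u|)\tag{11}$$
as $u\to0$ from either side.

Put $s_g=\min\{1,\sqrt{g_xg_y/p_0}\}$. The $u$-derivative of the integrand of $\Lambda(u,g)$ is $fp_u\Theta(\sqrt{g_xg_y/p_u})$. Since $\Theta$ is continuous, and constant on $[1,\infty)$, we have uniformly in $g$
$$\Lambda(u,g)=\Lambda(0,g)+u\int fp_0\,\Theta(s_g)+o(|u|).\tag{12}$$
Let $g_u$ attain $\Lambda(u)$. By (12), $I_{p_0}(g_u)\le I_{p_0}(h)+O(|u|)$.

Concavity of $\min\{1,\sqrt{ab}\}$ gives $s_{(g_u+h)/2}\ge(s_{g_u}+s_h)/2$. Since $h$ is a minimizer, it follows that
$$\int p_0\Big[\frac{\Phi(s_{g_u})+\Phi(s_h)}2-\Phi\Big(\frac{s_{g_u}+s_h}2\Big)\Big]\le\frac{I_{p_0}(g_u)-I_{p_0}(h)}2=O(|u|).$$
Strict convexity of $\Phi$ on $[0,1]$ forces $s_{g_u}\to s_h$ in measure with respect to $p_0\,dx\,dy$. Now (12) at $g=g_u$, together with $\Lambda(0,g_u)\le\Lambda(0)$, gives (11). ∎

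## 6. Proof of Theorem 4

Put $C_*=4/(3K^2)$ and $c=4/K$. We first show that $R_p(2J-\delta)\sim C_*\delta^3$.

In (3) we may replace $q$ by $\min(q,p)$, and so write $q=p(1-V/2)^2$. Thus $R_p(2J-\delta)$ is the infimum of $\int p\,\Psi(V)$ over continuous $V:Q\to[0,2]$ such that
$$2(J-|\Gamma|)+\int_\Gamma V\,d\ell\ge\delta\quad\text{for every path }\Gamma,\tag{13}$$
where $d\ell$ is the length element.

Use Fermi coordinates $(\tau,\xi)$ in a tube around $\Gamma_0$. In these coordinates the metric $p\,dx\,dy$ is $A^2d\tau^2-d\xi^2$, with $A=1$ and $A_\xi=0$ on $\Gamma_0$. Computing the curvature in both coordinate systems gives $-A_{\xi\xi}/A=\frac2p\partial_x\partial_y\log p$. Hence
$$A=1-\tfrac12\kappa(\tau)\xi^2+O(|\xi|^3).$$
The measure with density $p$ becomes $2A\,d\tau\,d\xi$. A path in the tube is a graph $\xi(\tau)$ with $\xi(0)=\xi(J)=0$ and $|\dot\xi|\le A$, and conversely. Along it, $d\ell=\sqrt{A^2-\dot\xi^2}\,d\tau$.

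### The one-dimensional problem

The form $\mathcal E$ is coercive, being a positive definite compact perturbation of $\int\dot\xi^2$. By weak compactness and Fatou's lemma, a minimizer $w$ for $K$ exists. Comparing $w$ with its constant multiples gives $\mathcal E(w)=\frac13\int w^{-2/3}$, so
$$\int w^{-2/3}=\tfrac34K.$$
For $\xi\in H_0^1$, the competitor $w_\varepsilon=\sqrt{w^2+\varepsilon\xi^2}$ satisfies $\mathcal E(w_\varepsilon)\le\mathcal E(w)+\varepsilon\mathcal E(\xi)$. Minimality of $w$ and Fatou's lemma as $\varepsilon\downarrow0$ give
$$\mathcal E(\xi)\ge\frac13\int w^{-8/3}\xi^2.\tag{14}$$
In particular $w>0$ on $(0,J)$. Indeed, an interior zero $\tau_0$ would give $w=O(|\tau-\tau_0|^{1/2})$, and $w^{-8/3}$ would not be locally integrable.

We also note that $K$ is approached by Lipschitz competitors that are positive on $(0,J)$. Replace $w$ on $[0,\varepsilon]$ by its linear interpolant, and do the same near $J$. The modified functions converge to $w$ in $H^1$. The new contribution of $[0,\varepsilon]$ to $\int w^{-2/3}$ is $3\varepsilon w(\varepsilon)^{-2/3}$. This tends to $0$ along a sequence, because $w^{-2/3}$ is integrable.

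### Upper bound on $R_p$

Take $\chi\in C_c(0,J)$ with $0\le\chi\le1$, and put
$$v(\tau,\xi)=\tfrac13\chi\,w^{-2/3}\big(c-\xi^2/w^2\big)_+ .$$
By (14), every $\xi\in H_0^1$ satisfies
$$\mathcal E(\xi)+\int v(\tau,\xi(\tau))\,d\tau\ge\beta:=\frac c3\int\chi w^{-2/3}.$$
Here $\beta\uparrow1$ as $\chi\uparrow1$.

Let $V=\delta\,v(\tau,\xi/\sqrt\delta)$, extended by zero outside the tube. Paths with $2(J-|\Gamma|)\ge\delta$ satisfy (13) automatically. All other paths converge uniformly to $\Gamma_0$ as $\delta\to0$. This follows from compactness of the set of paths parametrized by $x+y$, upper semicontinuity of length, and uniqueness of $\Gamma_0$.

For those paths, use
$$A-\dot\xi^2/A\le\sqrt{A^2-\dot\xi^2}\le A-\dot\xi^2/(2A).$$
Together with $V=O(\delta)$ and coercivity of $\mathcal E$, this gives, uniformly,
$$2(J-|\Gamma|)+\int_\Gamma V\,d\ell\ge(1-o(1))\Big(\mathcal E(\xi)+\int V\,d\tau\Big)\ge(1-o(1))\beta\delta .$$
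So $V$ satisfies (13) with right side $(1-o(1))\beta\delta$. By (10) and $\int_{-1}^1(1-\alpha^2)^{5/2}d\alpha=5\pi/16$, its cost is
$$\int p\,\Psi(V)\le(1+o(1))\frac{(c\delta)^3}{36}\int w^{-2/3}=(C_*+o(1))\delta^3 .$$
Letting $\chi\uparrow1$ gives $\limsup R_p(2J-\delta)/\delta^3\le C_*$.

### Lower bound on $R_p$

Let $u$ be one of the Lipschitz competitors above, and let $V$ satisfy (13). For small $\delta$, the graphs $\xi=\alpha\sqrt{c\delta}\,u(\tau)$, $|\alpha|\le1$, are paths $\Gamma_\alpha$. Uniformly in $\alpha$,
$$2(J-|\Gamma_\alpha|)=\alpha^2c\delta\,\mathcal E(u)+o(\delta).$$
The probability density $\nu(\alpha)=\frac8{3\pi}(1-\alpha^2)^{3/2}$ on $[-1,1]$ satisfies
$$\int\alpha^2\nu=\frac16,\qquad\int\nu^{5/3}=\frac56\Big(\frac8{3\pi}\Big)^{2/3}.$$
Average (13) against $\nu$ and use $d\ell\le A\,d\tau$. This gives
$$\iint VA\,\nu\,d\alpha\,d\tau\ge\delta\Big(1-\frac c6\mathcal E(u)-o(1)\Big).\tag{15}$$

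Let $\Psi^*(z)=\max_{0\le V\le2}\{zV-\Psi(V)\}$ for $z\ge0$. By (10) and positivity of $\Psi$ on $(0,2]$, we have $\Psi^*(z)\le Cz^{5/3}$ for all $z\ge0$, and
$$\Psi^*(z)\sim\tfrac35(\pi/\sqrt3)^{2/3}z^{5/3}\qquad(z\downarrow0).$$
On the region swept out by the $\Gamma_\alpha$, the measure with density $p$ is $2A\sqrt{c\delta}\,u\,d\alpha\,d\tau$. Integrate the inequality $\Psi(V)\ge zV-\Psi^*(z)$ over this region, with
$$z=\frac{(c\delta)^{3/2}\nu(\alpha)}{8u(\tau)}.$$
Use (15) for the first term and dominated convergence for the second. Uniformly in $V$,
$$\delta^{-3}\int p\,\Psi(V)\ge\frac{c^2}4-\frac{c^3}{24}\Big(\mathcal E(u)+\int u^{-2/3}\Big)-o(1).$$
The bracket can be made arbitrarily close to $K$, and $c^2/4-c^3K/24=C_*$. Hence $R_p(2J-\delta)\sim C_*\delta^3$.

### From $R_p$ to $S_p$

Let $t=2J-\delta$. By Section 3, $S_p(t)$ is the maximum of the concave function
$$\theta\mapsto e^\theta R_p(te^{-\theta/2})-(e^\theta-1-\theta).$$
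Its value at $0$ is $R_p(t)\ge0$. For fixed $\varepsilon>0$, its values at $\pm\varepsilon\delta$ are $-\varepsilon^2\delta^2/2+O(\delta^3)$, which is negative for small $\delta$. So the maximum lies in $|\theta|\le\varepsilon\delta$, and
$$R_p(2J-\delta)\le S_p(2J-\delta)\le e^{\varepsilon\delta}R_p\big(2J-(1+J\varepsilon)\delta\big).$$
Divide by $\delta^3$, let $\delta\downarrow0$, and then let $\varepsilon\downarrow0$. ∎

### Two examples

If $\kappa\equiv0$, the minimizer satisfies $\dot w^2=w^{-2/3}-w_0^{-2/3}$, where $w_0=\max w$. Substituting $w=w_0\sin^3\vartheta$ gives $J=4w_0^{4/3}$ and $\int w^{-2/3}=3\sqrt J$. Thus $K=4\sqrt J$, and the constant in Theorem 4 is $1/(12J)$.

Next take the density $p=Ce^{-(x-y)^2}$, where $C>1$ is the normalizing constant. The diagonal is the unique maximizer, $J=\sqrt C$, and $\kappa=4/C>0$. So the constant is strictly less than $1/(12J)$. A smooth positive density that equals $C$ near the diagonal and is at most $C$ elsewhere has the same $J$, but has $\kappa\equiv0$. Hence the lower tail, unlike the upper tail, is not determined by $J(p)$.
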